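\documentclass[12pt]{article}
\usepackage[a4paper,textwidth=16cm,textheight=23cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,xspace,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\PV}{\ensuremath{{\sf PV_1}}\xspace}
\newcommand{\APC}{\ensuremath{{\sf APC_1}}\xspace}
\newcommand{\TPV}{\ensuremath{{\sf T_{PV}}}\xspace}
\newcommand{\T}{\ensuremath{{\sf T}}\xspace}
\newcommand{\SB}{\ensuremath{{\sf S^1_2}}\xspace}
\newcommand{\Sfull}{\ensuremath{{\sf S_2}}\xspace}
\newcommand{\NP}{\ensuremath{{\sf NP}}\xspace}
\newcommand{\coNP}{\ensuremath{{\sf coNP}}\xspace}
\newcommand{\NPpoly}{\ensuremath{{\sf NP/poly}}\xspace}
\newcommand{\Fals}{\ensuremath{{\sf Fals}}}
\newcommand{\Prf}{\ensuremath{{\sf Prf}}}
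\newcommand{\Col}{\ensuremath{{\sf Col}}}
\newcommand{\dWPHP}{\ensuremath{{\sf dWPHP}}}

\begin{document}

\title{Average-case algorithms from feasible proofs of $\NP\ne\coNP$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if Cook's theory \PV or Je\v{r}\'abek's theory \APC proves $\NP\ne\coNP$, then every problem in \NP is solvable on average by p-size circuits. Hence, if \NP is hard on average for p-size circuits, for example if one-way functions exist, then $\NP=\coNP$ is consistent with \APC, even together with all true universal sentences. Earlier unprovability results for these theories concern much stronger statements, such as subexponential average-case circuit lower bounds. Ours is conditional but applies to the uniform worst-case conjecture itself. The proof combines the reconstruction of Nisan-Wigderson generators from interactive witnessing, developed by Kraj\'{i}\v{c}ek (2011) and Pich (2020), with a teacher who issues proofs of false formulas and revokes them by rewinding the student.

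The result extends to higher levels of the polynomial hierarchy. We also observe that adding sharply bounded replacement or double-length induction to \PV turns the question into the corresponding question for full bounded arithmetic.
\end{abstract}

\section{Introduction}

The conjecture $\NP\ne\coNP$ says that no propositional proof system has short proofs of all tautologies \cite{CR}. We would like to know what kind of reasoning could establish it. For deterministic circuit lower bounds a partial answer comes from natural proofs \cite{RR,Rba}: arguments of a certain constructive kind would yield algorithms that we do not believe to exist. In this paper we obtain an answer of the same form for $\NP\ne\coNP$, with `constructive' meaning provable in a standard theory of bounded arithmetic.
\medskip

The theories in question are Cook's \PV \cite{Cook,KPT}, which captures p-time reasoning, and its probabilistic extension \APC \cite{Japc}. They formalize a large part of complexity theory, cf.\ \cite{MP,Oli}. The main tool for showing that they do not prove a lower bound is due to Kraj\'{i}\v{c}ek \cite{Knw}. A proof gives a student who finds errors of a given device after a few corrections from a teacher. If the device is built from a Nisan-Wigderson generator, the corrections can be tabulated, and the student turns into an algorithm for the problem underlying the generator. Pich \cite{Pclba} applied this to theories below \PV, and in \cite{Plearn} he used it to derive learning algorithms from interactive witnessing of circuit lower bounds.

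Pich and Santhanam \cite{PS} showed in this way that \PV does not prove that an \NP language is hard on average for co-nondeterministic circuits of subexponential size. Je\v{z}il and Tsintsilidas \cite{JT} extended this to \PV with double-length induction. Li and Oliveira \cite{LO} treated \APC and a similar separation on the third level of the polynomial hierarchy. Chen, Li and Oliveira \cite{CLO} reached worst-case polynomial bounds against co-nondeterministic circuits, but only for intuitionistic \SB. These results are unconditional. All of them, however, concern lower bounds for circuits at every large input length. As far as I know, it has remained open whether \PV proves $\NP\ne\coNP$, under any standard hardness assumption.

\subsection{Our contribution}

\noindent{\bf Algorithms from provability.} Our main result says that a proof of $\NP\ne\coNP$ in \APC yields, for each $L\in\NP$ and each constant $c$, p-size circuits deciding $L$ on all but a $1/n^c$ fraction of inputs. In other words,
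\begin{center}
{\em if \NP is hard on average for p-size circuits, then $\APC+\NP=\coNP$ is consistent,}
\end{center}
cf.\ Theorem \ref{t:main}. The theory may be extended by all true universal sentences. The assumption is mild: it asks only for inverse-polynomial hardness at infinitely many lengths, and it follows from the existence of one-way functions secure against p-size circuits. I do not know how to remove it.
\medskip

\noindent{\bf {\em Relation to earlier unprovability results.}} To show that a circuit lower bound is unprovable it is enough to fool the student at one input length. The circuit can be much bigger than the formulas it is tested on, and the teacher can be truthful about these formulas. This is also the setting of Kraj\'{i}\v{c}ek \cite{Kht}, who interpreted the NW-generator as a proof system and showed that, given an exponentially hard one-way permutation, one cannot efficiently find errors of nondeterministic circuits attempting to recognize tautologies.

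For $\NP=\coNP$ a single program has to work at all lengths. The student can then ask about formulas that are longer than the program and speak about its own proofs, and a truthful teacher loses at once. Overcoming this is our main technical contribution, cf.\ Section \ref{s:main}.

Other known results have a different nature. Kraj\'{i}\v{c}ek and Pudl\'ak \cite{KP} and Cook and Urquhart \cite{CU} showed that certain formulations of superpolynomial lower bounds for Extended Frege are not feasibly provable. They do not obtain a model in which all tautologies have proofs of polynomial size. G\"odel's theorem prevents a theory from proving lower bounds for a proof system whose soundness it cannot prove, cf.\ \cite{KPS}, but the statement $\NP\ne\coNP$ does not assert the soundness of any system. Ko\l{}odziejczyk and Thapen \cite{KT} used the hardness of factoring to obtain a model of \SB in which the polynomial hierarchy collapses to the linear hierarchy. That is a collapse of running times, not of quantifier alternations.
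\medskip

\noindent{\bf {\em Origin of the method.}} From the proof of \cite[Theorem 1]{Plearn}, and through it from \cite{Knw}, we take two ideas. After a challenge is planted in one row of the NW-generator, all corrections concerning other rows fit in a small table. Further, a play with few corrections is determined by a short trace. In \cite{Plearn} the shortness of the trace allows the learner to guess it. Here it implies that the student cannot remember a revoked proof.

Our proofs of formulas are a version of Lamport's one-time signatures \cite{Lam}. Making a signature incompressible by signing a long random string along with the message is an idea of Guan, Wichs and Zhandry \cite{GWZ}. The order in which we revoke proofs is modelled on the treatment of ranks in the $\varepsilon$-substitution method \cite{Ack}.
\medskip

\noindent{\bf Stronger theories.} Under analogous assumptions, ${\sf T}^i_2$ does not prove $\Sigma^p_{i+1}\ne\Pi^p_{i+1}$, cf.\ Theorem \ref{t:oracle}. For $\NP\ne\coNP$ itself our result stops at a natural boundary. Buss's theory \SB, or already \PV with sharply bounded replacement or double-length induction, proves $\NP\ne\coNP$ if and only if full bounded arithmetic \Sfull does, cf.\ Proposition \ref{p:boundary}. We leave this case open.

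\section{Preliminaries}

We identify numbers with binary strings. The length of $x$ is $|x|$, and $[n]=\{1,\dots,n\}$.

The language ${\sf PV}$ has a function symbol for each p-time algorithm. \PV is a universal theory in this language which proves induction for open formulas \cite{KPT}. It is contained in the theory \TPV of all universal ${\sf PV}$-sentences true in $\mathbb{N}$. The dual weak pigeonhole principle $\dWPHP({\sf PV})$ consists of the sentences
$$\forall v\ \forall a>0\ \forall b\ \exists y<a(|b|+1)\ \forall x<a|b|\ \ f(v,x)\ne y$$
for all ${\sf PV}$-functions $f$. We have $\APC=\PV+\dWPHP({\sf PV})$. Throughout the paper we work with the stronger theory
$$\T:=\TPV+\dWPHP({\sf PV}).$$

Every string $\phi$ is regarded as a propositional formula, with ill-formed strings standing for the constant $0$. The p-time predicate $\Fals(\phi,\alpha)$ says that $|\alpha|\le|\phi|$ and $\alpha$ is an assignment falsifying $\phi$. For a constant $k$, the p-time predicate $\Prf_k(e,\phi,\pi)$ says that $|\pi|\le t$ and the deterministic Turing machine with code $e$ accepts $(\phi,\pi)$ within $t$ steps, where $t=|e|(|\phi|+2)^k$. We assume a standard coding of machines, which allows padding.

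\begin{definition}[Formalization of $\NP=\coNP$]\label{d:col}
$\Col_k$ is the sentence
$$\exists e\ \forall\phi\ \big(\forall\alpha\,\neg\Fals(\phi,\alpha)\ \leftrightarrow\ \exists\pi\,\Prf_k(e,\phi,\pi)\big).$$
\end{definition}

$\NP=\coNP$ holds if and only if $\Col_k$ is true for some $k$. We will show the unprovability of $\neg\Col_k$ for a fixed $k$. This covers every formalization of $\NP\ne\coNP$ which implies $\neg\Col_k$, such as one that quantifies also over the exponent.
\medskip

\noindent{\bf On the choice of the sentence.} The quantifier over machines has to be inside the sentence. If $\NP\ne\coNP$, each particular machine errs on a particular formula, and \PV proves this by checking finitely many cases. Note also that $\neg\Col_k$ is not unprovable merely because the formula $\phi$ would have to be too long. If tautologies need superpolynomial nondeterministic circuits at all large lengths, then every sufficiently long $e$ errs already on a formula of length $|e|$.

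\begin{definition}[Average-case hardness]
A language $L$ is easy on average if for each constant $c$ there are p-size circuits which, for all sufficiently big $n$, decide $L$ on at least a $1-1/n^c$ fraction of $n$-bit inputs. A class is hard on average if it contains a language which is not easy on average.
\end{definition}

By Impagliazzo and Levin \cite{IL}, see also \cite{BT}, the restriction to the uniform distribution is inessential for \NP. In particular, \NP is hard on average if one-way functions secure against p-size circuits exist.

We use the following form of the KPT theorem, cf.\ also \cite{JT}. The variables $Y,Z$ may be tuples.

\begin{theorem}[\cite{KPT}]\label{t:kpt}
Let $U$ be a universal theory and $\chi$ an existential formula. If $U\vdash\forall e\,\exists Y\,\forall Z\,\chi(e,Y,Z)$, then there are terms $t_1,\dots,t_r$ such that $U$ proves
$$\chi(e,t_1(e),Z_1)\vee\chi(e,t_2(e,Z_1),Z_2)\vee\dots\vee\chi(e,t_r(e,Z_1,\dots,Z_{r-1}),Z_r).$$
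\end{theorem}

\section{Proof systems from hard search problems}\label{s:main}

Our starting point is the following way of making an unsound proof system look sound.
\bigskip

\noindent\fbox{\parbox{0.97\textwidth}{\vspace{4pt}
{\bf A. Solutions as proofs.} Take a search problem in which almost all instances have solutions but solutions are hard to find. Assign to each formula $\phi$ a list of instances, and declare that a proof of $\phi$ is a list of their solutions. This system proves false formulas too. However, a feasible argument that starts from the assumption `every tautology has a proof' receives solutions only by invoking this assumption. It may be unable to exhibit a proof of a formula together with a falsifying assignment.
\vspace{4pt}}}
\bigskip

Two obstacles stand between box A and a model of $\NP=\coNP$. First, the description of the system is fixed while formulas are arbitrarily long. We therefore generate all instances from one seed by the NW-generator.

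The second obstacle is self-reference. Let $\psi$ be a false formula and let $\phi$ express that $\psi$ has no proof. The student may ask the teacher to prove or falsify $\phi$. Falsifying $\phi$ hands over a proof of $\psi$. So the teacher has to prove some false formulas, and she must avoid those which the student is going to falsify later. She can try a proof and rewind the student if it goes wrong, but the falsifying assignment she learns in this way may contain proofs issued during the trial.

We solve this by making each proof too long to be stored in assignments to formulas of comparable size. Assignments to much longer formulas are dealt with by nesting the rewindings according to length.

\subsection{Algorithms from witnessing $\NP\ne\coNP$}

Fix $k$. An {\em error} of $e$ is a triple $(\phi,\alpha,\pi)$ such that $\Fals(\phi,\alpha)$ and $\Prf_k(e,\phi,\pi)$. We consider algorithms that get $e$ and make requests of two kinds.
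\begin{itemize}
\item A {\em formula request} is a string $\phi$. A legal answer is either an assignment $\alpha$ with $\Fals(\phi,\alpha)$ or a proof $\pi$ with $\Prf_k(e,\phi,\pi)$, marked as such.
\item A {\em pigeon request} is a tuple $(f,v,a,b)$, where $a>0$ and $f$ comes from a fixed finite list of ${\sf PV}$-functions. A legal answer is $y<a(|b|+1)$ such that $f(v,x)\ne y$ for all $x<a|b|$.
\end{itemize}

\begin{lemma}[Witnessing]\label{l:wit}
If $\T\vdash\neg\Col_k$, then there are a constant $q$ and a deterministic p-time algorithm $S$ which, given $e$, makes at most $q$ successive requests and outputs an error of $e$ whenever all answers are legal.
\end{lemma}

\proof The proof of $\neg\Col_k$ uses $\dWPHP$ for finitely many functions $f$. Hence \TPV proves that for each $e$ one of the following holds:
\begin{itemize}
\item[(i)] $\exists\phi,\alpha,\pi\ (\Fals(\phi,\alpha)\wedge\Prf_k(e,\phi,\pi))$,
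\item[(ii)] $\exists\phi'\ \forall\alpha',\pi'\ (\neg\Fals(\phi',\alpha')\wedge\neg\Prf_k(e,\phi',\pi'))$,
\item[(iii)] for one of these $f$, $\ \exists v,a,b\ \forall y\ \big(a>0\wedge(y<a(|b|+1)\to\exists x<a|b|\ f(v,x)=y)\big)$.
\end{itemize}
With distinct variables in distinct disjuncts, this has the form $\forall e\,\exists Y\,\forall Z\,\chi$ for an existential $\chi$. Take the terms from Theorem \ref{t:kpt}. In round $i$, the algorithm $S$ evaluates $t_i$. If the values of $\phi,\alpha,\pi$ form an error, it outputs them. Otherwise it makes the formula request $\phi'$ and, for each $f$ with $a>0$, the corresponding pigeon request. It puts the answers into $Z_i$ and sets the remaining components to $0$. If the answers are legal, the $i$-th disjunct from Theorem \ref{t:kpt} is then false. Since the disjunction is true, $S$ finds an error in some round. \qed
\bigskip

A circuit $B(u,z)$ with $u\in\{0,1\}^m$ defines a search problem: $z$ is a {\em solution} for the instance $u$ if $B(u,z)=1$.

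\begin{theorem}[Solving search problems from provability]\label{t:search}
There is an absolute constant $k_0$ such that the following holds for each $k\ge k_0$. Assume $\T\vdash\neg\Col_k$. Then for each $c\ge1$ there is $D$ such that for all sufficiently big $m$ and each circuit $B(u,z)$ of size at most $m^c$ with $u\in\{0,1\}^m$, if at most a $2^{-m^{1/c}}$ fraction of instances have no solution, then a circuit of size $m^D$ finds a solution for at least a $1/m^D$ fraction of instances.
\end{theorem}

\proof Except for $k_0$, the constants below may depend on $c$, $k$ and the \T-proof. They do not depend on $m$ or $B$.
\medskip

\noindent{\it The generator.} We use the polynomial design of Nisan and Wigderson \cite{NW}. Let $p$ be the least prime with $p\ge m$. For $x\in\mathbb{N}$ let $g_x$ be the polynomial over $\mathbb{F}_p$ whose coefficients are the base-$p$ digits of $x$. A {\em seed} is a 0-1 matrix $w=(w_{i,j})$ with $0\le i<m$ and $j\in\mathbb{F}_p$. The instance in {\em row} $x$ is
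$$u_x(w):=\big(w_{0,g_x(0)},\dots,w_{m-1,g_x(m-1)}\big).$$
For uniform $w$ each $u_x(w)$ is uniform. Two distinct rows $x,x'<p^d$ read fewer than $d$ common bits of $w$, because $g_x-g_{x'}$ is a nonzero polynomial of degree less than $d$.
\medskip

\noindent{\it The proof system.} The {\em scale} of a formula $\phi$ is the least $s\ge1$ such that $|\phi|\le m^s$. For $\phi$ of scale $s$ and $R\in\{0,1\}^{m^{s+1}}$ let
$$M(\phi,R):=\phi\,10\dots0\,R,$$
where the part $\phi\,10\dots0$ has length $m^s+1$. Thus all these strings for scale $s$ have the same length $\ell_s=m^{s+1}+m^s+1$, and $M(\phi,R)$ determines $\phi$ and $R$. Fix an injective p-time coding $\langle s,j,i,b\rangle\in\mathbb{N}$ of quadruples whose value is bounded by a polynomial in $s+j+i+b$.

A {\em $w$-proof} of $\phi$ is a tuple $(j,R,z_1,\dots,z_{\ell_s})$, written with fields of fixed length, where $j\in[m]$, $R\in\{0,1\}^{m^{s+1}}$ and for each $i\in[\ell_s]$,
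$$z_i\ \text{ is a solution for the instance in row }\ \langle s,j,i,M(\phi,R)_i\rangle.$$
The {\em header} of this proof is $(\phi,j,R)$.

Since $m^s\le m(|\phi|+1)$, one fixed machine recognizes $w$-proofs of $\phi$, given $\sigma=(1^m,B,w)$, in time $(|\sigma|+2)^{k_0}(|\phi|+2)^{k_0}$. It rejects overlong strings without reading them to the end. This defines $k_0$. Hardwiring $\sigma$ and padding, we get a code $e_w$, computable from $\sigma$ in p-time, such that $\Prf_k(e_w,\phi,\pi)$ holds if and only if $\pi$ is a $w$-proof of $\phi$.

Let $S$ and $q$ be given by Lemma \ref{l:wit}. The length of a legal answer is polynomial in $|e_w|$ and the length of the request, and there are at most $q$ requests. So there is a constant $C$ such that, on input $e_w$ and with legal answers, $S$ runs in time $m^C$. In particular, its requests and its output have length at most $m^C$. We let $S$ halt with output `fail' whenever it would exceed this time or $q$ requests, or output something that is not an error.

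All formulas that appear now have scale at most $C$. Let $X$ be the set of rows $\langle s,j,i,b\rangle$ with $s\in[C]$, $j\in[m]$, $i\in[\ell_s]$ and $b\in\{0,1\}$. There is a constant $d$ such that all rows in $X$ are smaller than $m^d$.
\medskip

\noindent{\it The players.} Call an answer {\em $s$-legal} if it is legal and it is not an assignment for a formula of scale greater than $s$. We define deterministic algorithms $P_C,P_{C-1},\dots,P_0$, each with input $e_w$, such that $P_s$ outputs an error whenever its answers are $s$-legal. The last one, $P_0$, will need no falsifying assignments at all.

Put $P_C:=S$. For $s\ge1$, the algorithm $P_{s-1}$ keeps a list $\Lambda$ of answers, initially empty. It repeatedly runs $P_s$ from the start, answering its requests by the entries of $\Lambda$ in order, and then acts as follows.
\begin{itemize}
\item[1.] {\em Forward.} If $P_s$ makes a request after $\Lambda$ is exhausted, $P_{s-1}$ makes the same request and appends the answer to $\Lambda$.
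\item[2.] {\em Revoke.} Suppose that $P_s$ outputs an error $(\phi,\alpha,\pi)$, that $\phi$ has scale exactly $s$, and that for some $i$ the $i$-th request of $P_s$ was $\phi$ and the $i$-th entry of $\Lambda$ is a proof with the same header as $\pi$. Then $P_{s-1}$ takes the least such $i$, replaces the $i$-th entry by $\alpha$ and deletes all later entries.
\item[3.] {\em Stop.} In any other case $P_{s-1}$ halts with the output of $P_s$.
\end{itemize}
The part of $\Lambda$ preceding an entry never changes while the entry stays in the list. Hence each entry keeps answering the request for which it was made.

\begin{claim}\label{c:players}
There are constants $q=q_C\le\dots\le q_0$ such that $P_s$ always halts after at most $q_s$ requests, in time $m^{O(1)}$. If all its answers are $s$-legal, $P_s$ outputs an error of $e_w$.
\end{claim}

We proceed by downward induction on $s$, the case $s=C$ being Lemma \ref{l:wit}. Associate with $\Lambda$ the vector in $\{0,1\}^{q_s}$ which has $1$ exactly at the positions of entries that $P_{s-1}$ inserted in step 2. Step 1 does not change this vector. Step 2 changes some coordinate from $0$ to $1$ and preserves the earlier ones, so it increases the vector lexicographically. Step 2 is therefore used fewer than $2^{q_s}$ times, and we can take $q_{s-1}=q_s2^{q_s}$. The algorithm $P_{s-1}$ runs $P_s$ a constant number of times, which gives the time bound. Finally, forwarded $(s-1)$-legal answers are $s$-legal, and so are the assignments inserted in step 2. Thus $P_s$ never fails when $P_{s-1}$ gets $(s-1)$-legal answers. This proves the claim.
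\medskip

\noindent{\it The experiment.} Put $Q:=q_0$ and assume $m\ge Q$. Choose independently and uniformly a seed $w$ and strings
$$R_{j,s}\in\{0,1\}^{m^{s+1}},\qquad \rho_j\in\{0,1\}^{3m^C}\qquad(j\in[Q],\ s\in[C]).$$
For $x\in X$ let $W(x)$ be the least solution for $u_x(w)$, or the all-zero string if there is none. Run $P_0$ on $e_w$ and answer its $j$-th request as follows.
\begin{itemize}
\item A formula $\phi$ of scale $s$ is answered by the proof with header $(\phi,j,R_{j,s})$ whose solutions are taken from $W$. We say that this header is {\em issued} and that the rows of these solutions are {\em revealed}.
\item A pigeon request $(f,v,a,b)$ is answered by the number formed by the first $\lceil\log_2(a(|b|+1))\rceil$ bits of $\rho_j$.
\end{itemize}
We call these the {\em original answers}. The $j$-th original answer is determined by the request, $j$, $w$, $\rho_j$ and $R_{j,1},\dots,R_{j,C}$.

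With probability at least $1-m^d2^{-m^{1/c}}$, all rows in $X$ have solutions, and then all answers to formula requests are $0$-legal. A pigeon request has at least $a$ legal answers among fewer than $2a(|b|+1)$ equally likely ones, and $|b|\le m^C$. Whatever happened before, its answer is thus legal with probability at least $1/(4m^C)$. Put $\gamma:=(4m^C)^{-Q}$. By Claim \ref{c:players},
\begin{equation}\label{e:error}
\Pr[P_0\text{ outputs an error}]\ \ge\ \big(1-m^d2^{-m^{1/c}}\big)\gamma.
\end{equation}

The heart of the proof is that this error almost never uses a proof we handed out.

\begin{claim}\label{c:trace}
The probability that $P_0$ outputs an error $(\phi,\alpha,\pi)$ in which the header of $\pi$ has been issued is at most $2^{-m}$.
\end{claim}

Consider such a run. Let $s$ be the scale of $\phi$ and $(\phi,j,R_{j,s})$ the header of $\pi$, so that the $j$-th request of $P_0$ was $\phi$. Let $\Lambda_0$ be the list of original answers. For $t=1,\dots,C$ let $\Lambda_t$ be the list with which $P_{t-1}$ stops when its own answers are $\Lambda_{t-1}$. By step 3, each $P_t$ outputs $(\phi,\alpha,\pi)$ when its answers are $\Lambda_t$.

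Every entry of $\Lambda_t$ is either an entry of $\Lambda_{t-1}$, answering the same request, or an assignment for a formula of scale $t$. By induction, every entry of $\Lambda_s$ is of one of two types:
\begin{itemize}
\item[(a)] an assignment of length at most $m^s$,
\item[(b)] the $j'$-th original answer for some $j'\in[Q]$, given to the same request as in the run of $P_0$.
\end{itemize}
In case (b) we have $j'\ne j$. Otherwise $\Lambda_s$ would contain a proof with the header of $\pi$ as an answer to the request $\phi$, and $P_{s-1}$ would have revoked it instead of stopping.

Define the {\em trace} of $\Lambda_s$ by keeping the entries of type (a) and replacing each entry of type (b) by its number $j'$. There are at most
$$(2^{m^s+1}+Q)^Q\le 2^{3Qm^s}$$
possible traces. Given the trace and all random choices other than $R_{j,1},\dots,R_{j,C}$, we can recover $\Lambda_s$ entry by entry. Indeed, running $P_s$ on the entries recovered so far gives the next request, and for $j'\ne j$ this request determines the $j'$-th original answer. Having $\Lambda_s$, we get the output of $P_s$, which contains $R_{j,s}$.

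Consequently, for fixed $j$, $s$ and fixed values of all random choices except $R_{j,s}$, at most $2^{3Qm^s}$ values of $R_{j,s}$ lead to a run of the considered kind with these $j$ and $s$. The probability in question is therefore at most
$$\sum_{j\in[Q]}\ \sum_{s\in[C]}2^{3Qm^s-m^{s+1}}\ \le\ 2^{-m}$$
for sufficiently big $m$. This proves the claim.
\medskip

\noindent{\it Reconstruction.} By (\ref{e:error}) and Claim \ref{c:trace}, with probability at least $\gamma/2$ the output of $P_0$ contains a $w$-proof whose header $(\phi,j,R)$ has not been issued. Let $s$ be the scale of $\phi$. We show that this proof contains a solution for a row of $X$ which has not been revealed.

Rows of the form $\langle s,j,\cdot,\cdot\rangle$ can be revealed only by the $j$-th original answer. If this answer does not exist or is not a proof of a formula of scale $s$, none of them is revealed. Otherwise it has a header $(\phi',j,R')$ with $(\phi',R')\ne(\phi,R)$. Then $M(\phi,R)$ and $M(\phi',R')$ differ at some position $i$, and the row $\langle s,j,i,M(\phi,R)_i\rangle$ is not revealed.

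Since $|X|\le m^d$, there is a row $x^*\in X$ such that, with probability at least $\gamma/(2m^d)$, the row $x^*$ is not revealed and the output contains a solution for it. By averaging, fix all $R_{j,s}$, all $\rho_j$ and all bits of $w$ not read by row $x^*$ so that this bound is preserved. The remaining $m$ bits of $w$ form a uniform instance $u=u_{x^*}(w)$.

For each $x\in X\setminus\{x^*\}$, the instance $u_x(w)$, and hence $W(x)$, now depends on fewer than $d$ bits of $u$. All these values of $W$ can be stored in a table with at most $m^d2^d$ entries. Our circuit, given $u$, forms $w$ and $e_w$ and simulates the experiment using the table. It gives up if $W(x^*)$ is needed. Otherwise it outputs the solution for row $x^*$ contained in the output of $P_0$, if there is one. The circuit has size $m^{O(1)}$ and succeeds on at least a $\gamma/(2m^d)=m^{-O(1)}$ fraction of instances. \qed

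\subsection{Consistency of $\NP=\coNP$}

It remains to pass from weak solvers for almost total search problems to good heuristics for decision problems. This is a standard direct product argument. Almost total search problems were derived from the average-case hardness of \NP by Hub\'a\v{c}ek, Naor and Yogev \cite{HNY}.

\begin{theorem}[Main theorem]\label{t:main}
Let $k\ge k_0$. If $\T\vdash\neg\Col_k$, then every language in \NPpoly is easy on average. Hence, if \NP or even just \NPpoly is hard on average, then $\T+\Col_k$ is consistent, and neither \PV nor \APC proves $\NP\ne\coNP$.
\end{theorem}

\proof Let $L\in\NPpoly$ and $\delta=1/n^{c'}$ for a positive integer $c'$. Let $\mu$ be the fraction of $n$-bit strings that belong to $L$. Put $t:=n/\delta^2$ and $m:=tn$. Consider the search problem whose instance is a tuple $(x_1,\dots,x_t)$ of $n$-bit strings, and whose solution is a tuple $(y_1,\dots,y_t)$ such that $y_i$ witnesses $x_i\in L$ for at least $(\mu-\delta/2)t$ indices $i$. It is defined by a circuit of size $m^{O(1)}$. By Hoeffding's inequality, at most an $e^{-\delta^2t/2}=e^{-n/2}$ fraction of instances have no solution. Theorem \ref{t:search}, applied with a sufficiently big $c$, gives a p-size circuit $A$ which solves at least an $\eta$ fraction of instances, for some $\eta=n^{-O(1)}$.

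For $x\in\{0,1\}^n$ consider the following trial. Choose a random $i\in[t]$, put $x_i:=x$, choose the other $x_j$ at random and run $A$. Let $\beta(x)$ be the probability that the $i$-th component of the output witnesses $x\in L$. Put
$$\Gamma:=\{x\ ;\ \beta(x)\ge\eta/2t\}\subseteq L.$$

We claim that $\Gamma$ has density at least $\mu-\delta$. Suppose not. Then, except with probability $e^{-n/2}$, fewer than $(\mu-\delta/2)t$ components of a random instance lie in $\Gamma$. In that case $A$ can succeed only by finding a witness for some $x_i\notin\Gamma$. The probability that it finds such a witness is at most $t\cdot\mathrm{E}_x[\beta(x)\cdot 1_{x\notin\Gamma}]\le\eta/2$. So $\eta\le\eta/2+e^{-n/2}$, which is false for big $n$.

Repeat the trial $\lceil 2tn/\eta\rceil$ times. For each $x\in\Gamma$, no witness is found with probability at most $e^{-n}<2^{-n}$. We can thus fix the random choices so that a witness is found for all $x\in\Gamma$. The p-size circuit that accepts $x$ when it finds a witness errs only on $L\setminus\Gamma$, that is, on at most a $\delta$ fraction of inputs. \qed
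\bigskip

Since \T is sound, we also get an unconditional consequence. If $\Phi$ is any sentence whose truth implies that \NP is hard on average, for instance a formalization of the existence of one-way functions secure against p-size circuits, then \T does not prove $\Phi\wedge\neg\Col_k$.
\medskip

\noindent{\bf Comparison to witnessing of deterministic lower bounds.} The witnessing circuits in \cite[Theorem 1]{Plearn} have only oracle access to the device they refute. As discussed there, for deterministic circuits a witnessing with access to the full description exists under standard hardness assumptions. Our student knows the whole code $e_w$. This is harmless because the device is nondeterministic: knowing $e_w$ does not help to find its accepting computations. For the same reason the method says nothing about the provability of ${\sf P}\ne\NP$.

\section{Stronger theories}\label{s:stronger}

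Let $h$ be a function such that $|h(x)|$ is polynomially bounded in $|x|$. The language ${\sf PV}(h)$ has a symbol for each p-time algorithm with oracle $h$. Let $\T(h)$ consist of all true universal ${\sf PV}(h)$-sentences and $\dWPHP({\sf PV}(h))$. The sentence $\Col^h_k$ is defined like $\Col_k$, with formulas replaced by circuits with $h$-gates and with machines having access to $h$.

\begin{theorem}[Consistency with oracles]\label{t:oracle}
Let $k$ be a sufficiently big constant.
\begin{itemize}
\item[1.] If \NPpoly is hard on average for p-size circuits with $h$-gates, then $\T(h)+\Col_k$ is consistent.
\item[2.] If $\NP^h/{\sf poly}$ is hard on average for p-size circuits with $h$-gates, then $\T(h)+\Col^h_k$ is consistent.
\end{itemize}
\end{theorem}

\proof Theorem \ref{t:kpt} applies to the true universal theory of ${\sf PV}(h)$, so Lemma \ref{l:wit} holds with a student who has oracle $h$. The players $P_s$ and the circuits constructed in Theorems \ref{t:search} and \ref{t:main} use the student as a subroutine and so become oracle algorithms. Claim \ref{c:trace} uses only that the players are deterministic and that $|\alpha|\le|\phi|$ for falsifying assignments. This gives part 1. In part 2 the circuit $B$, the machine $e_w$ and the predicate $\Fals$ use $h$ as well, which affects none of the steps. \qed
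\bigskip

In part 1 we can let $h$ solve any total \NP search problem, such as factoring or polynomial local search. The principle asserting its totality can thus be added to \APC, as long as \NP stays hard on average in the presence of some solver for it.

In part 2 let $h$ be the characteristic function of a $\Sigma^p_i$-complete set. Then $\T(h)$ contains, up to renaming symbols, the universal theory ${\sf PV}_{i+1}$, which is a conservative extension of ${\sf T}^i_2$ \cite{KPT}. The sentence $\Col^h_k$ expresses $\Sigma^p_{i+1}=\Pi^p_{i+1}$. Therefore ${\sf T}^i_2+\dWPHP({\sf PV}_{i+1})$ does not prove $\Sigma^p_{i+1}\ne\Pi^p_{i+1}$, provided that $\Sigma^p_{i+1}$ is hard on average for p-size circuits with $\Sigma^p_i$-gates.
\medskip

\noindent{\bf The boundary of the method.} The constant $Q$ in the proof of Theorem \ref{t:search} is a tower of exponentials in $q$, so the argument does not tolerate even logarithmically many rounds. There is a reason for this. Consider the following two subtheories of \SB, which lie just above \PV, cf.\ \cite{JT}. The first adds the replacement scheme ${\sf BB}(\Sigma^b_1)$, which collects witnesses for all $i\le|x|$ into one sequence. The second adds ${\sf LLIND}({\sf s}\Sigma^b_1)$, which is induction up to $||x||$ for strict $\Sigma^b_1$ formulas, that is, formulas $\exists y\le t\ \theta$ with $\theta$ open.

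\begin{proposition}\label{p:boundary}
Over $\PV+\Col_k$, each of ${\sf BB}(\Sigma^b_1)$ and ${\sf LLIND}({\sf s}\Sigma^b_1)$ implies \Sfull. Hence $\PV+{\sf BB}(\Sigma^b_1)$, $\PV+{\sf LLIND}({\sf s}\Sigma^b_1)$ or \SB proves $\neg\Col_k$ if and only if \Sfull does.
\end{proposition}

\proof Work in a model of \PV with an element $e$ witnessing $\Col_k$. By the Cook-Levin theorem, which is provable in \PV \cite{Ppcp}, each formula $\forall y\le t\ \theta(x,y)$ with $\theta$ open is equivalent to the statement that $\phi(x)$ is a tautology, for a ${\sf PV}$-function $\phi$. So it is equivalent to $\exists\pi\,\Prf_k(e,\phi(x),\pi)$, in which $\pi$ is bounded. Eliminating quantifiers from the inside out, every bounded formula is equivalent to a strict $\Sigma^b_1$ formula with the parameter $e$. It suffices to derive induction up to $|x|$ for each bounded formula $\psi(i)$, since this axiomatizes \Sfull \cite{Buss}.

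Assume ${\sf BB}(\Sigma^b_1)$. For each $i\le|x|$ there is a witness for $\psi(i)$ or a witness for $\neg\psi(i)$. Collect them into one sequence. With this sequence as a parameter, $\psi(i)$ is equivalent for $i\le|x|$ to an open formula, and \PV proves induction for open formulas.

Assume ${\sf LLIND}({\sf s}\Sigma^b_1)$ and that $\psi(i)\to\psi(i+1)$ for all $i<|x|$. For $j\le||x||$ consider the bounded formula
$$\chi(j):=\forall i\le|x|\ \big(\psi(i)\to\psi(\min(i+2^j,|x|))\big).$$
We have $\chi(0)$ and $\chi(j)\to\chi(j+1)$. Hence $\chi(||x||)$ holds, which gives $\psi(0)\to\psi(|x|)$.

The last assertion follows because all three theories lie between one of the first two and \Sfull. \qed

\section{Concluding remarks and open problems}

\noindent{\bf Full bounded arithmetic.} By Proposition \ref{p:boundary}, the next step in the usual hierarchy of theories is already the last one.

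\begin{question}
Is $\NP=\coNP$ consistent with \Sfull under a plausible hardness assumption?
\end{question}

A model of this theory contains solutions to all its instances of polynomial local search. This suggests that one would need hardness against circuits with oracles for such problems, as in Theorem \ref{t:oracle}.
\medskip

\noindent{\bf Worst-case assumptions.} Average-case hardness enters because one seed has to provide more hard instances than it has bits. Can the assumption of Theorem \ref{t:main} be weakened to $\NP\not\subseteq{\sf P/poly}$? If it could be weakened to $\NP\ne\coNP$, the unprovability would be unconditional, since \T is sound.
\medskip

\noindent{\bf Concrete proof systems.} Under our assumption and $\NP\ne\coNP$, the p-bounded proof system in a model of $\T+\Col_k$ necessarily has a nonstandard code. The theorem thus obstructs a feasible argument against all proof systems at once. It does not decide whether \PV is consistent with Extended Frege having polynomial-size proofs of all tautologies.

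\end{document}
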